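\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{Singularity formation for the Skyrme model in all dimensions $d\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the co-rotational Skyrme model on $\R^{1+d}$ blows up in finite time for an open set of smooth data in every dimension $d\geq4$. Previously, this was known only for $d=5$, with a description of the solution inside a backward light cone. For $d\geq5$ we show that the self-similar profile of the strong field model is stable under the full flow, and we follow the solution in all of space, up to the forward light cone of the singularity. Although the solution is asymptotically self-similar, its gradient grows like an explicit multiple of $(T-t)^{-2}$, the square of the self-similar rate. This growth takes place in a thin shell outside the backward light cone. For $d=4$ we obtain blowup by concentration of an instanton from a monotone second-order energy.
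\end{abstract}

\maketitle

\section{Introduction}

The Skyrme model \cite{S61} arises from the nonlinear sigma model by adding a term which is quartic in the derivatives of the field. For maps $\Psi:\R^{1+d}\to\mathbb S^d$, its action is
\[
\int_{\R^{1+d}}\frac\alpha2\langle\partial_\mu\Psi,\partial^\mu\Psi\rangle+\frac\beta4\Big(\langle\partial_\mu\Psi,\partial^\mu\Psi\rangle^2-\langle\partial_\mu\Psi,\partial_\nu\Psi\rangle\langle\partial^\mu\Psi,\partial^\nu\Psi\rangle\Big),
\]
where $\alpha\geq0$ and $\beta>0$. We consider \textit{co-rotational} maps $\Psi(t,x)=(\frac xr\sin\psi,\cos\psi)$ with $\psi=\psi(t,r)$ and $r=|x|$. In terms of $\ve:=\sqrt{\alpha/(\beta(d-1))}$, the equation of motion is
\begin{align}\label{skyrme}
\begin{split}
\Big(\ve^2&+\frac{\sin^2\psi}{r^2}\Big)(\partial_t^2\psi-\partial_r^2\psi)-\frac1r\Big((d-1)\ve^2+\frac{(d-3)\sin^2\psi}{r^2}\Big)\partial_r\psi\\
&+\frac{\sin(2\psi)}{2r^2}\Big((d-1)\ve^2+(\partial_t\psi)^2-(\partial_r\psi)^2+\frac{(d-2)\sin^2\psi}{r^2}\Big)=0,
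\end{split}
\end{align}
see \cite{CMS23}. If $\psi$ is a solution, then $\psi(t/\ell,r/\ell)$ solves the equation with parameter $\ve/\ell$. Hence all values $\ve>0$ describe the same model, which we call the \textit{full} model.

Throughout, $n:=d+2$. A solution is called \textit{smooth} if $\psi=ru$, where $u$ is smooth as a radial function on a subset of $\R^{1+n}$. For $\ve>0$, all smooth data have a \textit{lifespan} $T\in(0,\infty]$, and the solution is smooth on
\[
\Omega_T:=\{(t,r)\in[0,\infty)^2:r>t-T\}.
\]
If $T<\infty$, then $\partial_r\psi$ is unbounded near $(T,0)$, see Lemma \ref{cauchy}. Global regularity holds for $d=2$ by Creek \cite{C13} and for $d=3$ by Li \cite{L21}. This paper treats all the remaining dimensions.

\subsection{The strong field limit}
The case $\ve=0$ is the scale invariant \textit{strong field} model. For $d\geq5$, Chen, McNulty, and Sch\"orkhuber \cite{CMS23} found that it has the self-similar solution $U(\frac r{T-t})$, where
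\begin{equation}\label{profile}
U(\rho)=\arccos\Big(\frac{a-b\rho^2}{a+\rho^2}\Big),\qquad b:=1+2\sqrt{\frac{d-4}{3(d-2)}},\qquad a:=\frac{(d-2)b(b-1)}2.
\end{equation}
This formula makes sense up to
\[
\rho^*:=\sqrt{\frac{2a}{b-1}}=\sqrt{(d-2)b}\geq\sqrt5,
\]
where $U$ reaches $\pi$ with a square root singularity. The main theorem of \cite{CMS23} states that for $d=5$ and $\ve=0$ this solution is asymptotically stable in the backward light cone $\{r\leq T-t\}$. McNulty \cite{M24} extended that theorem to the full model, again for $d=5$ and inside the light cone, and pointed out that the case $d=4$ is open.

\subsection{The main results}
We write $\tilde U(\rho):=\rho^{-1}U(\rho)$ and
\[
\mc K_T:=\{(t,r):0\leq t<T,\ 0\leq r\leq\tfrac32(T-t)\}.
\]
Our first result gives stability in this wider cone, for both models and all $d\geq5$.

\begin{theorem}\label{Th:cone}
Let $d\geq5$ and let $k>\frac n2$ be an integer. There are $\delta,C>0$ and $\omega\in(0,1)$ with the following property. Suppose that $\ve\geq0$ and $\mb f\in C^\infty_\rad(\overline{\B^n_2})^2$ satisfy
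\[
\eta:=\ve+\|\mb f\|_{H^k(\B_2^n)\times H^{k-1}(\B^n_2)}\leq\delta.
\]
Then there is $T$ with $|T-1|\leq C\eta$ such that Equation \eqref{skyrme} has a unique smooth solution $\psi=ru$ on $\mc K_T$ with $(u,\partial_tu)|_{t=0}=(\tilde U,U')+\mb f$, and
\[
u(t,r)=\frac1{T-t}\Big[\tilde U\Big(\frac r{T-t}\Big)+\varphi\Big(t,\frac r{T-t}\Big)\Big],
\]
where, for all $t\in[0,T)$,
\begin{equation}\label{decay}
\|\varphi(t,\cdot)\|_{H^k(\B^n_{3/2})}+(T-t)\|\partial_t\varphi(t,\cdot)\|_{H^{k-1}(\B^n_{3/2})}\leq C\eta(T-t)^\omega.
\end{equation}
If $k>\frac n2+1$, then $T$ is a Lipschitz function of $(\mb f,\ve)$.
\end{theorem}

For the full model, we describe these solutions everywhere outside the forward light cone of the singularity.

\begin{theorem}\label{Th:global}
In Theorem \ref{Th:cone}, let $\ve>0$ and extend the data from $\B^n_2$ to arbitrary smooth radial data on $\R^n$. Then $T$ is their lifespan, and the solution $\psi$ on $\Omega_T$ has the following properties.
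\begin{enumerate}[(i)]
\item There is a continuous, scale invariant function $\psi_*$, depending only on $d$, such that
\[
\lim_{\mu\to0^+}\psi(T+\mu t,\mu r)=\psi_*(t,r)
\]
locally uniformly on $\{r\geq0,\ r>t\}$. The function $\psi_*(-1,\cdot)$ is a strictly increasing extension of $U$ to $[0,\infty)$ with a limit $U_\infty\in(\pi,2\pi)$, and $\psi(T,r)\to U_\infty$ as $r\to0^+$.
\item For every $r_1>0$,
\[
\lim_{t\to T^-}(T-t)^2\sup_{r\leq r_1}|\partial_r\psi(t,r)|=\frac{c_d}\ve,\qquad c_d:=\frac{4(b-1)}{(d-2)b(b+1)}.
\]
\item As $t\to T^-$, there are radii $r_*(t)=(\rho^*+o(1))(T-t)$ such that
\[
\frac{\psi\big(t,r_*(t)+(T-t)^3y\big)-\pi}{\ve\rho^*(T-t)}\to\Theta(y)\quad\text{in }C^1_{\mathrm{loc}}(\R),\qquad\text{where}\quad\int_0^{\Theta(y)}\sqrt{1+z^2}\,dz=\frac{c_d\,y}{\ve^2\rho^*}.
\]
\end{enumerate}
\end{theorem}

The last result settles the case $d=4$, in which the mechanism is different.

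\begin{theorem}\label{Th:four}
Let $d=4$, $\ve>0$, and $\eta>0$. There are $r_0,c>0$ and a nonempty set $\mc D\subset C^\infty_\rad(\overline{\B^6_{r_0}})^2$, open in the $C^2\times C^1$ topology, with the following property. All smooth radial data $(u,\partial_tu)|_{t=0}$ on $\R^6$ whose restriction belongs to $\mc D$ have a finite lifespan $T$. Moreover, there is a decreasing function $\la$ such that, for all $t\in[0,T)$,
\[
c(T-t)^2\leq\la(t)\leq\eta(T-t),\qquad\sup_{r\leq T}\Big|\psi(t,r)-2\arctan\frac r{\la(t)}\Big|\leq\eta.
\]
\end{theorem}

We add a few comments.
\begin{itemize}
\item The data in Theorems \ref{Th:global} and \ref{Th:four} are arbitrary outside a ball, so they may be chosen with finite energy and any topological degree. By scaling, the smallness of $\ve$ does not restrict $\alpha,\beta>0$. Together with \cite{C13,L21}, we conclude that for $d\geq2$ the co-rotational Skyrme model forms singularities if and only if $d\geq4$.
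\item For $d=5$, $\ve=0$, and $k=5$, Theorem \ref{Th:cone} gives the stability result of \cite{CMS23} on a larger region, with smallness in $H^5\times H^4$ instead of $H^6\times H^5$. The choice $k=4$ is also allowed.
\item Theorem \ref{Th:global} is new even for $d=5$, where the limit in (ii) equals $\frac25\sqrt{\beta/\alpha}$. It shows that the rate $(T-t)^{-1}$ seen in the light cone \cite{M24} is not the blowup rate of the gradient. By (i), the map $\Psi(T,\cdot)$ is discontinuous at the origin. The hypothesis $\ve>0$ is necessary, see Remark \ref{Rem:sf}.
\item We do not determine the exact rate of $\la$ in Theorem \ref{Th:four}.
\end{itemize}

\subsubsection{Discussion and related results}
Self-similar solutions of the strong field model were first constructed in \cite{M20}. The quartic term of the action is the Yang-Mills action of a pullback connection, and for $\ve=0$ the function $\cos\psi$ solves the equivariant Yang-Mills equation. This is explained by Jeong \cite[Section 1.5]{J26}, who traces it to Lukierski and to Bizo\'n, Chmaj, and Tabor. For static solutions in $d=4$ it is noted in \cite{BHRT17}. The change of variables \eqref{defW} is due to Li \cite{L21} for $d=3$. Jeong observed that it interpolates between the wave maps and Yang-Mills equations, and he used it to prove soliton resolution in that dimension.

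Under this correspondence, \eqref{profile} is the Yang-Mills profile of Bizo\'n and Biernat \cite{BB15}. Its stability was proved in \cite{D14,CDGH16} for $d=5$ and in \cite{G22,G24,DO24} for higher dimensions. We take the linear theory from there, and for $\ve=0$ Theorem \ref{Th:cone} is essentially a translation of those results. Treating the wave maps terms as a decaying perturbation was proposed in \cite{CMS23} and carried out for $d=5$ in \cite{M24}. The global results \cite{G24,DO24} do not describe the Skyrme model beyond $\rho^*$, where the Yang-Mills profile leaves the range of the cosine.

Blowup for the Yang-Mills equation in $d=4$ is due to Krieger, Schlag, and Tataru \cite{KST09} and to Rapha\"el and Rodnianski \cite{RR12}. From \cite{RS10,RR12} we borrow the idea that the Bogomolny factorization produces a favorable sign in second-order energy estimates. A nonlinear Bogomolny variable is used for wave maps in \cite{BKT13}. Our proof of Theorem \ref{Th:four} does not rely on the results of these papers.

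\subsection{Outline of the proof}

\subsubsection*{Semilinear formulation} In Section \ref{Sec:semi} we remove all derivatives from the nonlinearity. At small scales, the new nonlinearity converges to a \textit{periodic extension} of the Yang-Mills cubic.

\subsubsection*{The interior region} On $\mc K_T$ the profile stays below $\pi$, and the equation is a regular perturbation of the Yang-Mills equation. Theorem \ref{Th:cone} then follows from a fixed point argument in Section \ref{Sec:int}.

\subsubsection*{The exterior region} The lateral boundary of $\mc K_T$ is spacelike. In Section \ref{Sec:ext} we integrate from there along characteristics and obtain $C^1$ convergence in the new variable. The limit crosses the level corresponding to $\psi=\pi$ transversally. At this level the change of variables degenerates at the rate $T-t$, which accounts for the additional power in Theorem \ref{Th:global}.

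\subsubsection*{Four dimensions} In Section \ref{Sec:four} we introduce a second-order energy with a cubic correction. When it is negative, it controls the distance to the instanton and forces the scale to shrink. A further correction makes it nonincreasing, so that it stays negative.

\subsection{Notation and conventions}
All functions are real valued, and radial functions are identified with their profiles. We denote by $\B^n_R$ the open ball of radius $R$ about $0\in\R^n$, and we put $\Lambda:=\xi^j\partial_j$. As usual, $x\lesssim y$ means $x\leq Cy$, and $x\simeq y$ means $x\lesssim y\lesssim x$. We freely use Moser's estimates in $H^k$ for $k>\frac n2$, and the classical local theory for $\partial_t^2v-\Delta v=G(v,x)$ with smooth $G$. The latter consists of local existence, uniqueness in domains of dependence, and persistence of smoothness in such domains as long as $v$ is bounded.

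\section{Semilinear formulation}\label{Sec:semi}

For $\sigma\geq0$, let
\[
m(y,\sigma):=\sqrt{\sigma^2+\sin^2y},\qquad\mc W(\psi,\sigma):=\int_0^\psi m(y,\sigma)\,dy.
\]
The map $\mc W(\cdot,\sigma)$ is an odd, increasing homeomorphism of $\R$. Its inverse $\mc Y(w,\sigma)$ is jointly continuous, and smooth for $\sigma>0$. We define
\begin{equation}\label{defF}
F(w,\sigma):=2(d-2)w-\int_0^{\mc Y(w,\sigma)}\sin^2(y)\,P\Big(\frac{\sigma^2}{m(y,\sigma)^2}\Big)m(y,\sigma)\,dy,
\end{equation}
where $P(\theta):=3(d-2)-(d-3)\theta+\theta^2$. In the variable
\begin{equation}\label{defW}
W(t,r):=\mc W(\psi(t,r),\ve r),
\end{equation}
Equation \eqref{skyrme} is equivalent to
\begin{equation}\label{eqW}
\partial_t^2W-\partial_r^2W-\frac{d-3}r\partial_rW+\frac{F(W,\ve r)}{r^2}=0
\end{equation}
wherever $m(\psi,\ve r)\neq0$. The calculation is given in Appendix \ref{App}.

\begin{lemma}\label{Le:F}
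The function $F(\cdot,0)$ is $2$-periodic and equals $(d-2)w(w-1)(w-2)$ on $[0,2]$. The derivative $\partial_wF$ is bounded on $\R\times[0,\infty)$. For $w$ in a bounded set and $0<\sigma\leq1$,
\begin{equation}\label{Fest}
\begin{gathered}
|\partial_wF(w,\sigma)-\partial_wF(w,0)|\lesssim\sigma^{3/2},\\
|F(w,\sigma)-F(w,0)|+\sigma|\partial_\sigma F(w,\sigma)|\lesssim\sigma^{3/2}|w|.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial_wF=2(d-2)-h(\sin\mc Y,\sigma)$, where $h(s,\sigma):=s^2P(\frac{\sigma^2}{\sigma^2+s^2})$. Thus $\partial_wF$ is continuous and bounded. The function $\sin^2\mc Y(w,0)$ is $2$-periodic. On $[0,2]$ it equals $w(2-w)$, because $w=1-\cos\mc Y$ there. Integration gives the formula for $F(\cdot,0)$, and periodicity follows since $F(2,0)=0$.

Next, $|\partial_sh|\lesssim|s|$, $|\partial_\sigma h|\lesssim\sigma$, and $\partial_\sigma\mc Y=-\partial_\sigma\mc W/m$. For bounded $\psi$,
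\[
|\partial_\sigma\mc W|=\int_0^{|\psi|}\frac\sigma m\,dy\leq\sigma^{1/2}\int_0^{|\psi|}|\sin y|^{-1/2}dy\lesssim\sigma^{1/2}.
\]
Hence $|\partial_\sigma\partial_wF|\lesssim\sigma^{1/2}$. We integrate this in $\sigma$ and in $w$, using $F(0,\sigma)=0$.
\end{proof}

To handle the origin, we pass to $v:=r^{-2}W$, regarded as a radial function of $x\in\R^n$. With the smooth function $S(z,x):=\sin(|x|z)/|x|$, we have
\[
v=\mc V(u,x,\ve):=\int_0^u\sqrt{\ve^2+S(z,x)^2}\,dz.
\]
Denote the inverse map by $u=\mc U(v,x,\ve)$. Equation \eqref{eqW} becomes
\begin{equation}\label{eqv}
\partial_t^2v-\Delta v=\mc N(v,x,\ve):=\int_0^{\mc U(v,x,\ve)}S^2P\Big(\frac{\ve^2}{\ve^2+S^2}\Big)\sqrt{\ve^2+S^2}\,dz.
\end{equation}
For $\ve>0$, the functions $\mc V$, $\mc U$, and $\mc N$ are smooth on $\R\times\R^n$, since $\partial_u\mc V\geq\ve$. Therefore smooth solutions of \eqref{skyrme} correspond exactly to smooth radial solutions of \eqref{eqv}. For $\ve=0$, the set $\mc O':=\{u>0,\ |x|u<\pi\}$ is mapped onto $\mc O:=\{v>0,\ |x|^2v<2\}$, and on $\mc O$ we find the Yang-Mills nonlinearity
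\begin{equation}\label{YM}
\mc N(v,x,0)=(d-2)v^2(3-|x|^2v).
\end{equation}
For $\mu>0$, the definitions give
\begin{equation}\label{scaling}
\mu\,\mc U(\mu^{-2}v,\mu\xi,\ve)=\mc U(v,\xi,\mu\ve),\qquad\mu^4\mc N(\mu^{-2}v,\mu\xi,\ve)=\mc N(v,\xi,\mu\ve).
\end{equation}

\begin{lemma}\label{Le:smooth}
On compact subsets of $\mc O'$, the function $\mc V$ and each of its $(u,x)$-derivatives are bounded and Lipschitz in $\ve\in[0,1]$, uniformly in $(u,x)$. The same holds for $\mc U$ and $\mc N$ on compact subsets of $\mc O$.
\end{lemma}
\begin{proof}
The integrands defining $\mc V$ and $\mc N$ have the form $h(\ve,S)$, where $h$ is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $1$ or $3$. Write $\int_0^uh\,dz=u\int_0^1h(\ve,y\Sigma)\,dy$, where $\Sigma:=S(uy,x)/y$ is smooth and positive on $[0,1]\times\mc O'$. Every $(u,x)$-derivative of $h(\ve,y\Sigma)$ is a linear combination of the functions $((S\partial_S)^jh)(\ve,y\Sigma)$ with smooth coefficients independent of $\ve$. Each $(S\partial_S)^jh$ has the same homogeneity as $h$, and is therefore Lipschitz on bounded sets. This proves the claim for both integrals as functions of $(u,x)$.

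If $(v,x)$ ranges over a compact subset of $\mc O$, then $(\mc U,x)$ stays in a compact subset of $\mc O'$, because $\mc U(v,x,1)\leq\mc U(v,x,\ve)\leq\mc U(v,x,0)$. There $\partial_u\mc V\geq S\gtrsim1$, and the remaining claims follow by implicit differentiation.
\end{proof}

Since $|\partial_v\mc N|\lesssim S^2\leq|x|^{-2}$, the next lemma applies to \eqref{eqv} when $\ve>0$. Note that if $v$ is unbounded near the origin, then so are $u$ and $\partial_r\psi$.

\begin{lemma}\label{cauchy}
Let $G\in C^\infty(\R\times\R^n)$ be radial in $x$, with $|\partial_vG|\lesssim|x|^{-2}$. For all smooth radial data there is $T\in(0,\infty]$ such that $\partial_t^2v-\Delta v=G(v,x)$ has a unique smooth solution on $\Omega_T$ and, if $T<\infty$, this solution is unbounded on $[0,T)\times\B^n_{r_0}$ for every $r_0>0$.
\end{lemma}
\begin{proof}
On a compact characteristic triangle in $\{r>0\}$, the radial equation is a $(1+1)$-dimensional wave equation with a globally Lipschitz nonlinearity, so Picard iteration solves it on the whole triangle. Thus smooth data at a time $t_0$ determine a smooth solution on $\{0\leq t-t_0<r\}$. Together with local existence near the origin, this gives a solution on $\R^n$ for a short time. Let $[0,T)\times\R^n$ be the maximal slab of existence. Letting $t_0\to T^-$ extends the solution to $\Omega_T$. If $T<\infty$ and $v$ were bounded on $[0,T)\times\B^n_{r_0}$, it would be smooth on $[0,T]\times\R^n$ and could be continued.
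\end{proof}

\section{The time evolution in the interior region}\label{Sec:int}

\subsection{First-order formulation}
Let $d\geq5$ and $\mc H^k:=H^k_\rad(\B^n_{3/2})\times H^{k-1}_\rad(\B^n_{3/2})$. In this section, $\|\cdot\|$ is the norm of $\mc H^k$. The profile \eqref{profile} corresponds to
\[
V(\xi):=\mc V(\tilde U,\xi,0)=\frac{1+b}{a+|\xi|^2},\qquad\mb V:=\big(V,(2+\Lambda)V\big).
\]
Since $\rho^*>2$, the graphs of $\tilde U$ and $V$ over $\overline{\B^n_2}$ are compact subsets of $\mc O'$ and $\mc O$, respectively. We use the similarity coordinates $\tau=\log\frac T{T-t}$ and $\xi=\frac x{T-t}$, and we write
\[
\big((T-t)^2v,(T-t)^3\partial_tv\big)(t,x)=\mb V(\xi)+\Phi(\tau)(\xi).
\]
By \eqref{scaling}, Equation \eqref{eqv} on $\mc K_T$ reads
\begin{equation}\label{abstract}
\partial_\tau\Phi=\mb L\Phi+\mb N(\Phi,\ve Te^{-\tau}),\qquad\mb L:=\begin{pmatrix}-\Lambda-2&1\\ \Delta+3(d-2)V(2-|\xi|^2V)&-\Lambda-3\end{pmatrix},
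\end{equation}
where
\[
\mb N(\mb u,\sigma):=\big(0,\ \mc N(V+u_1,\xi,\sigma)-\mc N(V,\xi,0)-\partial_v\mc N(V,\xi,0)u_1\big).
\]
We have $\mb N(0,0)=0$. Lemma \ref{Le:smooth}, Taylor's formula, and Moser's estimates give
\begin{equation}\label{Nest}
\|\mb N(\mb u,\sigma)-\mb N(\mb u',\sigma')\|\lesssim(\|\mb u\|+\|\mb u'\|+\sigma)\|\mb u-\mb u'\|+|\sigma-\sigma'|
\end{equation}
for small $\mb u,\mb u'\in\mc H^k$ and $\sigma,\sigma'\in[0,1]$.

\subsection{The linear time evolution}
Let $\mc R_T\mb h:=(T^2h_1(T\cdot),T^3h_2(T\cdot))$, and let $\mb g:=\partial_T\mc R_T\mb V|_{T=1}$ be the mode generated by time translation. The operator $\mb L$ is the linearization of the Yang-Mills equation at the solution of \cite{BB15}. We use the following result of Donninger and Ostermann \cite[Section 3]{DO24}, in the case of the constant height function $-1$ and the radius $\frac32$. It rests on the mode stability proved in \cite{CDGH16,G22}.

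\begin{theorem}[\cite{DO24}]\label{Th:lin}
Let $d\geq5$ and let $k>\frac n2$ be an integer. The closure of $\mb L$, initially defined on smooth radial pairs, generates a strongly continuous semigroup $\mb S$ on $\mc H^k$. There are $\omega>0$ and a bounded projection $\mb P$ onto $\langle\mb g\rangle$, commuting with $\mb S(\tau)$, such that for all $\tau\geq0$ and $\mb u\in\mc H^k$,
\[
\mb S(\tau)\mb P=e^\tau\mb P,\qquad\|\mb S(\tau)(1-\mb P)\mb u\|\lesssim e^{-\omega\tau}\|\mb u\|.
\]
\end{theorem}

We decrease $\omega$ so that $\omega<1$ and, if $k>\frac n2+1$, so that it is also admissible for $k-1$.

\subsection{The nonlinear time evolution}
Let $\mc X$ be the space of $\Phi\in C([0,\infty),\mc H^k)$ for which $\|\Phi\|_{\mc X}:=\sup_\tau e^{\omega\tau}\|\Phi(\tau)\|$ is finite. As in \cite{CMS23,M24}, we first solve a modified Duhamel equation. Abbreviating $\mb N(s):=\mb N(\Phi(s),\sigma e^{-s})$, it is
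\begin{equation}\label{LP}
\Phi(\tau)=\mb S(\tau)(\mb u-\mb C)+\int_0^\tau\mb S(\tau-s)\mb N(s)\,ds,\qquad\mb C:=\mb P\Big(\mb u+\int_0^\infty e^{-s}\mb N(s)\,ds\Big).
\end{equation}

\begin{proposition}\label{Pr:LP}
There is $\delta_0>0$ such that, for all sufficiently small $\mb u\in\mc H^k$ and $\sigma\geq0$, Equation \eqref{LP} has a unique solution with $\|\Phi\|_{\mc X}\leq\delta_0$. It is a Lipschitz function of $(\mb u,\sigma)$, and $\|\Phi\|_{\mc X}\lesssim\|\mb u\|+\sigma$.
\end{proposition}
\begin{proof}
The right-hand side of \eqref{LP} equals
\[
\mb K_{\mb u,\sigma}(\Phi)(\tau):=\mb S(\tau)(1-\mb P)\mb u+\int_0^\tau\mb S(\tau-s)(1-\mb P)\mb N(s)\,ds-\int_\tau^\infty e^{\tau-s}\mb P\mb N(s)\,ds.
\]
Along elements of $\mc X$, the bound \eqref{Nest} decays at the rate $\min\{2\omega,1\}>\omega$. Theorem \ref{Th:lin} therefore yields
\[
\|\mb K_{\mb u,\sigma}(\Phi)-\mb K_{\mb u',\sigma'}(\Phi')\|_{\mc X}\lesssim\|\mb u-\mb u'\|+|\sigma-\sigma'|+(\delta_0+\sigma)\|\Phi-\Phi'\|_{\mc X}
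\]
on the ball of radius $\delta_0$. Since $\mb K_{0,0}(0)=0$, all claims follow from the contraction principle.
\end{proof}

\subsection{Proof of Theorem \ref{Th:cone}}
By Lemma \ref{Le:smooth}, the data for $v$ are $\mb V+\mb h$, where $\mb h$ is smooth, and is of size $O(\eta)$ and Lipschitz in $(\mb f,\ve)$ in the norm of $H^k(\B_2^n)\times H^{k-1}(\B^n_2)$. For $T$ near $1$, the initial value for \eqref{abstract} is
\[
\mb u_T:=\mc R_T(\mb V+\mb h)-\mb V=(T-1)\mb g+O\big(\eta+(T-1)^2\big),
\]
and it depends continuously on $T$ in $\mc H^k$. Apply Proposition \ref{Pr:LP} with $(\mb u,\sigma)=(\mb u_T,\ve T)$. By \eqref{Nest},
\[
\mb C=\big(T-1+O(\eta+(T-1)^2)\big)\mb g,
\]
and $\mb C$ is continuous in $T$. The intermediate value theorem provides $T=1+O(\eta)$ with $\mb C=0$. For this $T$, the function $\Phi$ solves the Duhamel equation for \eqref{abstract}, and
\begin{equation}\label{Phidecay}
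\|\Phi(\tau)\|\lesssim\eta e^{-\omega\tau}.
\end{equation}

The cone $\mc K_T$ lies in the domain of dependence of its base. Consider the maximal smooth solution of \eqref{eqv} in $\mc K_T$, where for $\ve=0$ we use the polynomial \eqref{YM}. It satisfies the same Duhamel equation, so it agrees with $\Phi$ by Gr\"onwall's inequality and continuity. By \eqref{Phidecay} it is bounded up to any time $t_0<T$. Hence it exists on all of $\mc K_T$, and its graph stays in $\mc O$. Thus $u=\mc U(v,x,\ve)$ gives the unique smooth solution of \eqref{skyrme}. With $\sigma=\ve(T-t)$, Equation \eqref{scaling} shows that
\begin{align*}
\tilde U+\varphi&=\mc U(V+\Phi_1,\xi,\sigma),\\
U'+(1+\Lambda)\varphi+(T-t)\partial_t\varphi&=\partial_v\mc U(V+\Phi_1,\xi,\sigma)\big((2+\Lambda)V+\Phi_2\big).
\end{align*}
Now \eqref{decay} follows from \eqref{Phidecay} and Lemma \ref{Le:smooth}.

Finally, let $k>\frac n2+1$, and mark the quantities belonging to a second pair $(\mb f',\ve')$ by primes. Both solutions satisfy the Duhamel equation in $\mc H^{k-1}$. Applying $e^{-\tau}\mb P$ and letting $\tau\to\infty$ shows that their correction terms vanish in that space, so they are the solutions given by Proposition \ref{Pr:LP} for $k-1$. In $\mc H^{k-1}$ we may differentiate $\mc R_T\mb h$ in $T$, which gives
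\[
\mb u_T-\mb u'_{T'}=(T-T')\mb g+O\big(\delta|T-T'|+\delta_1\big),\qquad\delta_1:=\|\mb f-\mb f'\|_{H^k\times H^{k-1}}+|\ve-\ve'|.
\]
We subtract the identities $\mb C=0$ and $\mb C'=0$, and use \eqref{Nest} and Proposition \ref{Pr:LP}. The result is $|T-T'|\lesssim\delta|T-T'|+\delta_1$, which proves the Lipschitz bound for small $\delta$. \qed

\section{The time evolution in the exterior region}\label{Sec:ext}

\subsection{The extended profile}
A function $W=Z(s)$ of $s=\frac{T-t}r$ solves \eqref{eqW} with $\ve=0$ if and only if
\begin{equation}\label{ODE}
(1-s^2)Z''+(d-5)sZ'+F(Z,0)=0.
\end{equation}
For $s\geq s_*:=1/\rho^*$, the profile \eqref{profile} gives the solution $Z(s)=\frac{1+b}{1+as^2}$, and $Z(s_*)=2$. Since $F(\cdot,0)$ is globally Lipschitz, $Z$ extends uniquely to a $C^2$ solution on $(-1,\infty)$. We define
\[
\psi_*(t,r):=\mc Y\big(Z(-t/r),0\big)\quad\text{for }r>\max\{t,0\},\qquad\psi_*(t,0):=0\quad\text{for }t<0.
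\]

\begin{lemma}\label{Le:Z}
The function $Z$ is strictly decreasing on $[0,\infty)$. Moreover, $2<Z(0)<4$ and $-s_*^3Z'(s_*)=c_d$.
\end{lemma}
\begin{proof}
The explicit formula gives $\gamma:=-s_*Z'(s_*)=\frac{4(b-1)}{b+1}$, and hence the last claim. Since $\frac53\leq b<1+\frac2{\sqrt3}$, we have $1\leq\gamma<1.47$. Let
\[
G(w):=\int_0^wF(y,0)\,dy,\qquad H:=\tfrac12(1-s^2)(Z')^2+G(Z).
\]
By Lemma \ref{Le:F}, $0\leq G\leq\frac{d-2}4$ and $G(2)=0$. On $[0,s_*]$, Equation \eqref{ODE} implies
\[
H'=-(d-4)s(Z')^2\leq0,\qquad\big((1-s^2)^{4-d}H\big)'=2(d-4)s(1-s^2)^{3-d}G(Z)\geq0.
\]
The first inequality gives $H\geq H(s_*)=\frac12((d-2)b-1)\gamma^2>\frac{d-2}4$. Thus $Z'$ has no zero in $[0,s_*]$, which proves monotonicity and $Z(0)>2$. The second gives $|Z'(s)|\leq|Z'(s_*)|(1-s_*^2)^{-(d-5)/2}$, and therefore
\[
Z(0)-2\leq\gamma\Big(1+\frac1{(d-2)b-1}\Big)^{\frac{d-5}2}\leq1.47\,e^{3/10}<2.\qedhere
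\]
\end{proof}

\subsection{Convergence outside the cone}
We fix a solution as in Theorem \ref{Th:global} and allow constants to depend on it. It is smooth on $\mc K_T$, and $u(t,0)\to\infty$ as $t\to T^-$. By Lemma \ref{cauchy}, its lifespan is $T$. For $K\geq1$, the triangle
\[
\triangle_K:=\{(t,r):r+t\leq K,\ K^{-1}\leq r-t\leq5(r+t)\}
\]
is a compact subset of $\{r>|t|\}$. It has two characteristic sides, and its base lies on the line $r=-\frac32t$.

\begin{proposition}\label{Pr:ext}
Let $E_\mu(t,r):=W(T+\mu t,\mu r)-Z(-t/r)$. For each $K\geq1$, we have $\|E_\mu\|_{C^1(\triangle_K)}=O(\mu^\omega)$ as $\mu\to0^+$.
\end{proposition}
\begin{proof}
On the base, $E_\mu$ and its first derivatives are $O(\mu^\omega)$ by \eqref{Phidecay} and the one-dimensional Sobolev inequality near $|\xi|=\frac32$. The rescaled function $W(T+\mu t,\mu r)$ solves \eqref{eqW} with parameter $\mu\ve$. The boundedness of $\partial_wF$, together with \eqref{Fest} at the bounded values of $Z$, gives
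\[
|(\partial_t\mp\partial_r)(\partial_t\pm\partial_r)E_\mu|\lesssim|E_\mu|+|\partial_rE_\mu|+\mu^{3/2}\quad\text{on }\triangle_K.
\]
The function $3t+2r$ vanishes on the base and increases along both $\partial_t\pm\partial_r$. Backward characteristics remain in $\triangle_K$ until they reach the base. Let $M(\vartheta)$ be the maximum of $|E_\mu|+|\partial_tE_\mu|+|\partial_rE_\mu|$ on $\triangle_K\cap\{3t+2r\leq\vartheta\}$. Integration along the characteristics yields $M(\vartheta)\lesssim\mu^\omega+\int_0^\vartheta M$, and we conclude by Gr\"onwall's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{Th:global}}
In the region $r\leq-\frac32t$, the convergence in (i) follows from \eqref{decay}. The rest of any compact subset of $\{r\geq0,\ r>t\}$ lies in some $\triangle_K$. There we use Proposition \ref{Pr:ext}, the identity $\psi=\mc Y(W,\ve r)$, and the continuity of $\mc Y$. The other statements in (i) follow from Lemma \ref{Le:Z}, with $U_\infty=\psi_*(0,1)=\mc Y(Z(0),0)$.

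We return to the original coordinates and write $s=\frac{T-t}r$. Proposition \ref{Pr:ext}, applied with $\mu=r$ at the point $(-s,1)\in\triangle_1$, gives
\begin{equation}\label{Wasym}
W=Z(s)+O(r^\omega),\qquad r\partial_rW=-sZ'(s)+O(r^\omega)
\end{equation}
for small $r$, uniformly in $s\in[0,\frac23]$. In particular, $\psi$ is bounded there. We have $\partial_rW=m\,\partial_r\psi+\ve\partial_\sigma\mc W$ and $|\partial_\sigma\mc W|\leq|\psi|$. Consequently,
\begin{equation}\label{grad}
(T-t)^2\partial_r\psi=\frac{s^2}\ve\cdot\frac{\ve r}{\sqrt{\ve^2r^2+\sin^2\psi}}\,\big(-sZ'(s)+O(r^\omega)\big).
\end{equation}

For the upper bound in (ii), fix a small $\zeta>0$. By \eqref{Wasym} and Lemma \ref{Le:Z}, there is $r_\zeta>0$ such that $|\sin\psi|\gtrsim_\zeta1$ whenever $r\leq r_\zeta$, $s\in[0,\frac23]$, and $|s-s_*|\geq\zeta$. In this region, \eqref{grad} gives $|\partial_r\psi|\lesssim_\zeta r^{-1}\lesssim(T-t)^{-1}$. The same bound holds in $\mc K_T$ by \eqref{decay}, because radial functions satisfy
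\[
\rho|\partial_\rho\varphi(\rho)|\lesssim\|\varphi\|_{L^\infty}+\rho^{k-\frac n2}\|\nabla^k\varphi\|_{L^2}\lesssim\|\varphi\|_{H^k(\B^n_{3/2})}.
\]
This is the one-dimensional Sobolev inequality for $\varphi(\rho\,\cdot)$ on $[\frac12,1]$. On the compact set $[0,T]\times[r_\zeta,r_1]\subset\Omega_T$, the gradient is bounded. It remains to consider $|s-s_*|\leq\zeta$, where $r\to0$ as $t\to T^-$. Since the middle factor in \eqref{grad} is at most $1$, we obtain
\[
\limsup_{t\to T^-}\,(T-t)^2\sup_{r\leq r_1}|\partial_r\psi|\leq\ve^{-1}\max_{|s-s_*|\leq\zeta}s^3|Z'(s)|.
\]
The right-hand side tends to $c_d/\ve$ as $\zeta\to0$.

By (i) and the intermediate value theorem, there are radii $r_*(t)=(\rho^*+o(1))(T-t)$ with $\psi(t,r_*(t))=\pi$. At these radii the middle factor in \eqref{grad} equals $1$, so $(T-t)^2\partial_r\psi\to c_d/\ve$. This proves (ii).

Let $\Theta_t(y)$ denote the quotient in (iii). Then $\Theta_t(0)=0$, and by \eqref{grad} the derivatives $\Theta_t'$ are locally uniformly bounded. Hence so are the functions $\Theta_t$. It follows that $\sin^2\psi/(\ve r)^2=\Theta_t^2+o(1)$ at $r=r_*(t)+(T-t)^3y$, and \eqref{grad} becomes
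\[
\sqrt{1+\Theta_t^2}\;\Theta_t'=\frac{c_d}{\ve^2\rho^*}+o(1),
\]
locally uniformly in $y$. Integration gives (iii). \qed

\begin{remark}\label{Rem:sf}
For $\ve=0$, none of the solutions in Theorem \ref{Th:cone} extends to a smooth solution on $[0,T)\times\R^n$. Otherwise $W$ would be locally $C^{1,1}$ and would solve \eqref{eqW} almost everywhere, since $\nabla W$ and $F(W,0)$ vanish where $\sin\psi=0$. The proof of Proposition \ref{Pr:ext} would then give \eqref{Wasym} for $t<T$, and thus a point with $W=2$ and $\partial_rW\neq0$. This contradicts $\partial_rW=|\sin\psi|\,\partial_r\psi$.
\end{remark}

\section{The time evolution in four dimensions}\label{Sec:four}

In this section $d=4$, integrals in $r$ run over $(0,\infty)$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(r\,dr)$. Let
\[
g(w):=w(2-w),\qquad Q(r):=\frac{2r^2}{1+r^2}=\mc W(2\arctan r,0).
\]
Then $rQ'=g(Q)$, and $F(\cdot,0)=gg'$ on $[0,2]$.

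\subsection{An auxiliary equation}
Let $\nu>0$ be small. Unless stated otherwise, implicit constants do not depend on $\nu$. By scaling, it suffices to prove Theorem \ref{Th:four} for $\ve=\nu^4$. We put $L:=\nu^{-2}$. Fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and a function $F_\infty\in C_c^\infty(\R)$ equal to $gg'$ on $[-1,3]$. We replace $F(W,\ve r)$ in \eqref{eqW} by
\[
\chi(r/L)F(W,\ve r)+(1-\chi(r/L))F_\infty(W).
\]
Lemma \ref{cauchy} applies to this auxiliary equation. As long as $-1\leq W\leq3$, it reads
\begin{equation}\label{aux}
\partial_t^2W-\partial_r^2W-\frac1r\partial_rW+\frac{(gg')(W)}{r^2}=R:=-\chi(r/L)\frac{F(W,\ve r)-(gg')(W)}{r^2}.
\end{equation}
Our data will equal $(Q,0)$ for $r\geq2L$, so that $W=Q$ for $r\geq2L+t$. Define
\[
p:=\partial_tW,\qquad q:=\partial_rW-\frac{g(W)}r,\qquad A:=\partial_r-\frac{g'(W)}r,\qquad A^*=-\partial_r-\frac{1+g'(W)}r.
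\]
The functions $p=r^2\partial_tv$ and $q=r^2\partial_rv+r^3v^2$ vanish for large $r$, and they are $O(r^2)$ and $O(r^3)$ at the origin. This justifies the integrations by parts below. Equation \eqref{aux} takes the form
\begin{equation}\label{pq}
\partial_tq=Ap,\qquad\partial_tp=-A^*q+R.
\end{equation}

\subsection{The modified energy}
We set
\[
X:=\big(\|Ap\|^2+\|A^*q\|^2\big)^{1/2},\qquad\mc E:=\frac12X^2-2\int p^2q\,dr.
\]

\begin{lemma}\label{Le:id}
Solutions of \eqref{aux} as above satisfy
\[
\mc E'=-6\int(2-W)p\,q^2\,\frac{dr}r+3\int(Ap)q^2\,dr+\langle Ap,AR\rangle-4\int pqR\,dr.
\]
\end{lemma}
\begin{proof}
Since $g''=-2$, the time derivatives of $A$ and $A^*$ both equal $2p/r$. By \eqref{pq},
\begin{align*}
\tfrac12(X^2)'&=\langle Ap,AR\rangle+2\int p^2Ap\,dr+2\int pq\,A^*q\,dr,\\
\Big(2\int p^2q\,dr\Big)'&=2\int p^2Ap\,dr-4\int pq\,A^*q\,dr+4\int pqR\,dr.
\end{align*}
We subtract these identities. Integrating by parts, and using $\partial_rp=Ap+g'(W)p/r$ and $1+\frac12g'(W)=2-W$, we find
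\[
\int pq\,A^*q\,dr=\int\Big(\frac12\partial_rp-\frac{1+g'(W)}rp\Big)q^2dr=\frac12\int(Ap)q^2dr-\int(2-W)p\,q^2\frac{dr}r.\qedhere
\]
\end{proof}

We define the scale $\la=\la(t)$ by the condition $W(t,\la)=1$. With $z=\log(r/\la)$, let
\[
Q_\la:=Q(\cdot/\la)=1+\tanh z,\qquad\phi_\la:=g(Q_\la)=\cosh^{-2}z,
\]
and decompose
\[
W=Q_\la+w,\qquad p=\kappa\phi_\la+\tilde p,\qquad\kappa:=\frac1{2\tanh1}\int_{-1}^1p(t,\la e^z)\,dz.
\]
Finally, we put
\[
B:=\la\kappa^2,\qquad D:=\Big(\int(2-Q_\la)\phi_\la\,q^2\,\frac{dr}r\Big)^{1/2}.
\]
Let $A_\la$ and $A_\la^*$ be the operators $A$ and $A^*$ with $Q_\la$ in place of $W$. Then
\begin{equation}\label{alg}
A-A_\la=A^*-A_\la^*=\frac{2w}r,\qquad A_\la\phi_\la=0,\qquad A_\la w=q-\frac{w^2}r.
\end{equation}

\begin{lemma}\label{Le:coer}
If $\|w\|_\infty+\|p\|$ is sufficiently small, then
\begin{gather}
\la|\kappa|+\|\tilde p\|\lesssim\|p\|,\qquad\|w/r\|+\|w\|_\infty\lesssim\|q\|,\label{coer1}\\
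D+\|q/r\|+\|q\|_\infty+\|w/r^2\|+\|w/r\|_\infty+\|\tilde p/r\|+\|\tilde p\|_\infty\lesssim X.\label{coer2}
\end{gather}
\end{lemma}
\begin{proof}
All these norms are finite. The first bound follows from the Cauchy-Schwarz inequality and $\|\phi_\la\|\simeq\la$. Integration by parts gives
\[
\|A_\la^*q\|^2=\|\partial_rq\|^2+\int\big(1+2(2-Q_\la)^2\big)q^2\frac{dr}r.
\]
Together with \eqref{alg} and $\|q\|_\infty^2\leq2\|\partial_rq\|\|q/r\|$, this proves the bounds on $q$ and $D$.

If $f(\la)=0$, then in the variable $z$,
\[
f(z)=\int_0^z\frac{\cosh^2z'}{\cosh^2z}\,(rA_\la f)(z')\,dz'.
\]
The kernel is at most $4e^{-2|z-z'|}$, and it is at most $4e^{-|z-z'|}$ after multiplication by $r'/r=e^{z'-z}$. Young's inequality yields
\begin{equation}\label{hardy}
\|f/r\|+\|f\|_\infty\lesssim\|A_\la f\|,\qquad\|f/r^2\|\lesssim\|r^{-1}A_\la f\|,\qquad\|f/r\|_\infty\lesssim\|A_\la f\|_\infty.
\end{equation}
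We apply this to $f=w$ and absorb the term $w^2/r$ in \eqref{alg}, which gives all the bounds on $w$. Next, take $f=p-p(\la)\phi_\la$. The definition of $\kappa$ shows that $|\kappa-p(\la)|\lesssim\|f\|_\infty$. Hence \eqref{hardy}, \eqref{alg}, and $r\phi_\la\lesssim\la$ imply
\[
\|\tilde p/r\|+\|\tilde p\|_\infty\lesssim\|A_\la p\|\lesssim X+\|w\|_\infty\|\tilde p/r\|+\la|\kappa|\|w/r^2\|.
\]
The second term on the right is absorbed, and the third is $O(X)$.
\end{proof}

\subsection{The initial data}
Let $h\in C_c^\infty(1,2)$ be nonnegative and not identically zero. Since $g'(Q)<0$ for $r>1$,
\[
\int\phi_1^2A_1h\,dr=-3\int\phi_1^2\,g'(Q)h\,\frac{dr}r>0.
\]
After multiplying $h$ by a small positive constant, we therefore have
\[
\tfrac12\|A_1^*A_1h\|^2-2\int\phi_1^2A_1h\,dr=:-2c_1<0.
\]
Consider the data
\begin{equation}\label{data}
W=Q+\nu^2h,\qquad p=\nu\chi(\nu r)\phi_1.
\end{equation}
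They have $\la=1$, $\kappa=\nu$, $q=\nu^2A_1h+\nu^4h^2/r$, and $Ap=\nu^2\chi'(\nu r)\phi_1+2\nu^3h\phi_1/r$. Thus $\|Ap\|\lesssim\nu^3$ and $\mc E=-2c_1\nu^4+O(\nu^6)$. For a fixed $C_1$ and all small $\nu$, they satisfy
\begin{equation}\label{open}
\begin{gathered}
\tfrac12<\la<2,\qquad\partial_rW(\la)>0,\qquad\kappa>0,\\
\|w\|_\infty+\|p\|+\|q\|<C_1\nu,\qquad\mc E+c_1B^2<-\tfrac12c_1\nu^4.
\end{gathered}
\end{equation}
These conditions persist if we add $r^2\chi(r/L)\mb h$ to \eqref{data}, where $\mb h$ is smooth, radial, and sufficiently small in $C^2(\overline{\B^6_{2L}})\times C^1(\overline{\B^6_{2L}})$, depending on $\nu$.

\subsection{Collapse of the scale}

\begin{proposition}\label{Pr:collapse}
Let $\nu$ be sufficiently small, and let $W$ solve the auxiliary equation with data as above. Then its lifespan satisfies $T\lesssim\nu^{-1}$. The scale $\la$ extends to a $C^1$ function on $[0,T)$, and
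\begin{equation}\label{collapse}
\|w\|_\infty\lesssim\nu,\qquad\la X\lesssim\nu^2,\qquad\nu\sqrt\la\lesssim-\la'\lesssim\nu.
\end{equation}
\end{proposition}
\begin{proof}
Let $[0,t_1)\subset[0,T)$ be the maximal interval on which $\la$ continues as a $C^1$ solution of $W(t,\la)=1$ and
\begin{equation}\label{boot}
\|w\|_\infty+\|p\|+\|q\|<\nu^{1/2},\qquad\mc E<-\tfrac14c_1\nu^4.
\end{equation}
We work on this interval, where Lemma \ref{Le:coer} applies. Split the numerator of $R$ into
\[
E_0(W):=F(W,0)-(gg')(W),\qquad E_1(W,r):=F(W,\ve r)-F(W,0),
\]
and write $R=R_0+R_1$ accordingly. By Lemma \ref{Le:F},
\begin{equation}\label{E0}
E_0(W)=12\max\{-W,0\}^2-12\max\{W-2,0\}^2\quad\text{for }-1\leq W\leq3.
\end{equation}
Both maxima are bounded by $|w|$. The estimates \eqref{Fest} apply to $E_1$, because $\ve r\leq2\nu^2$ on the support of $R$.

\textit{Step 1: The energy.} By \eqref{pq}, the quantity
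\[
\frac12\|p\|^2+\frac12\|q\|^2+\int\chi(r/L)\int_0^{W}\big(E_0(y)+E_1(y,r)\big)dy\,\frac{dr}r
\]
is conserved. Its last term is $O(\|w\|_\infty\|w/r\|^2+(\ve L)^{3/2})=O(\|q\|^3+\nu^3)$. Hence \eqref{open}, \eqref{boot}, and \eqref{coer1} give
\begin{equation}\label{step1}
\|w\|_\infty+\|w/r\|+\|p\|+\|\tilde p\|+\|q\|+\la|\kappa|\lesssim\nu.
\end{equation}

\textit{Step 2: Consequences of $\mc E<0$.} Since $\phi_\la/(2-Q_\la)=Q_\la\leq2$, the Cauchy-Schwarz inequality gives $\int\phi_\la^2|q|\,dr\lesssim\|\phi_\la\|D\simeq\la D$. Moreover,
\[
\int\tilde p^2|q|\,dr\leq\|\tilde p\|\|\tilde p\|_\infty\|q/r\|\lesssim\nu X^2.
\]
It follows that $\frac14X^2-\mc E\lesssim BD$. Using \eqref{boot} and $D\lesssim X$, we obtain
\begin{equation}\label{step2}
X^2\lesssim BD,\qquad X\lesssim B,\qquad B\gtrsim\nu^2.
\end{equation}
In particular, $\kappa$ does not vanish, so it stays positive. Combining \eqref{step2} with $\la\kappa\lesssim\nu$ yields
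\begin{equation}\label{step2b}
\la X\lesssim\nu^2,\qquad X\lesssim\nu\kappa,\qquad X^2\lesssim\nu\kappa B.
\end{equation}

\textit{Step 3: The source term.} Let $\|R\|_*:=\|R/r\|+\|\partial_rR\|$. We have $\partial_rW=q+g(W)/r$ and $|g(W)|\lesssim|W|$. Where $W\notin[0,2]$, we also have $|g(W)|\lesssim|w|$. Thus \eqref{E0} and \eqref{Fest} give
\begin{align*}
\frac{|R_0|}r+|\partial_rR_0|&\lesssim\frac{|w|}{r^2}\Big(\frac{|w|}r+|q|\Big),\\
\frac{|R_1|}r+|\partial_rR_1|&\lesssim\ve^{3/2}r^{-1/2}\Big(\frac{Q_\la}r+\frac{|w|}r+|q|\Big).
\end{align*}
By scaling, $\|r^{-3/2}Q_\la\|\simeq\la^{-1/2}$. Interpolation between \eqref{step1} and \eqref{coer2} shows that $\|r^{-3/2}w\|+\|r^{-1/2}q\|\lesssim X^{1/2}\lesssim\la^{-1/2}$. Since $\la^{-1/2}=B^{-3/2}\kappa B$ and $\ve/B\lesssim\nu^2$, we conclude that
\begin{equation}\label{step3}
\|R\|_*\lesssim X^2+(\ve/B)^{3/2}\kappa B\lesssim\nu\kappa B.
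\end{equation}

\textit{Step 4: The parameters.} Differentiating $W(t,\la)=1$ and using \eqref{coer2} and \eqref{step2b}, we find
\begin{equation}\label{lambda}
\la\,\partial_rW(\la)=1+\la q(\la)=1+O(\nu^2),\qquad\frac{\la'}\la=-\frac{\kappa+\tilde p(\la)}{1+\la q(\la)}=-\kappa(1+O(\nu)).
\end{equation}
Because $\phi_\la$ is even in $z$,
\[
2\tanh(1)\,\kappa'=\int_{-1}^1(R-A^*q)(\la e^z)\,dz+\frac{\la'}\la\big(\tilde p(\la e)-\tilde p(\la/e)\big).
\]
Hence $|\kappa'|\lesssim X/\la+\|R\|_*+\kappa X\lesssim X/\la+\nu\kappa B$. Therefore,
\[
(B^2)'=2\frac{\la'}\la B^2+4\la\kappa B\kappa'\leq-(2-C\nu)\kappa B^2+C\kappa BX.
\]
By \eqref{step2}, $BX\lesssim B^{3/2}D^{1/2}$. Young's inequality now provides $C_0>0$, independent of $\nu$, such that
\begin{equation}\label{step4}
(B^2)'\leq-\kappa B^2+C_0\kappa D^2.
\end{equation}

\textit{Step 5: Monotonicity.} By \eqref{coer2},
\[
\|(2-W)p-\kappa(2-Q_\la)\phi_\la\|_\infty=\|(2-W)\tilde p-\kappa w\phi_\la\|_\infty\lesssim X.
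\]
The first term in Lemma \ref{Le:id} thus equals $-6\kappa D^2+O(X^3)$. The second is bounded by $3\|Ap\|\|q/r\|\|q\|_\infty\lesssim X^3$. The third is $O(X\|R\|_*)$, and so is the fourth, which is bounded by $4\|p\|\|q\|_\infty\|R/r\|$. By \eqref{step2}, \eqref{step2b}, and \eqref{step3},
\[
\mc E'\leq-6\kappa D^2+C\nu\kappa B^2.
\]
Set $c_0:=\min\{c_1,6/C_0\}$. Adding $c_0$ times \eqref{step4}, we obtain for small $\nu$
\[
(\mc E+c_0B^2)'\leq-(c_0-C\nu)\kappa B^2\leq0.
\]
In view of \eqref{open}, this gives $\mc E<-\frac12c_1\nu^4$ on $[0,t_1)$.

\textit{Step 6: Conclusion.} Steps 1 and 5 improve both inequalities in \eqref{boot}. Suppose that $t_1<T$. Then $W=O(r^2)$ uniformly on $[0,t_1]$, so the decreasing function $\la$ has a positive limit at $t_1$. By \eqref{lambda} and the implicit function theorem, it continues past $t_1$, and \eqref{boot} persists by continuity. This contradicts maximality, so $t_1=T$. Since $-\la'\simeq\la\kappa=\sqrt{\la B}$, the bounds \eqref{collapse} follow from \eqref{step1}, \eqref{step2}, and \eqref{step2b}. In particular, $-(\sqrt\la)'\gtrsim\nu$, which forces $T\lesssim\nu^{-1}$.
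\end{proof}

From now on, $\nu$ is so small that $T<L/2$.

\begin{lemma}\label{Le:zero}
In Proposition \ref{Pr:collapse}, $\la(t)\to0$ as $t\to T^-$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on the solution. Suppose that $\la$ is bounded below. Then $X$ is bounded by \eqref{collapse}, and \eqref{coer2} gives $|W|\lesssim r$. On $[0,T)\times\B^6_{r_0}$ with $r_0$ small, $v$ therefore solves \eqref{eqv} and satisfies $\langle v\rangle:=1+|v|\lesssim r^{-1}$ and $r^2|v|\leq1$. In this range,
\[
|\partial_v^j\nabla_x^l\mc N(v,x,\ve)|\lesssim\langle v\rangle^{2-j+l/2}.
\]
For $|v|\leq1$ this holds by smoothness. For $|v|\geq1$ it follows from \eqref{scaling} with $\mu=|v|^{-1/2}$, Lemma \ref{Le:smooth}, and the oddness of $\mc N$. The function $f:=\mc N(v,x,\ve)$ thus obeys
\begin{align*}
|f|+|\nabla f|&\lesssim r^{-5/2}+r^{-1}|\nabla v|,\\
|\nabla^2f|&\lesssim r^{-1}|\nabla^2v|+r^{-2}|\nabla v|+|\nabla v|^2+\langle v\rangle^3,\\
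|\nabla^3f|&\lesssim r^{-1}|\nabla^3v|+r^{-2}(|\nabla^2v|+|\nabla v|)+|\nabla v||\nabla^2v|+|\nabla v|^3+\langle v\rangle^{7/2}.
\end{align*}
On balls in $\R^6$ we have Hardy's inequalities for the weights $r^{-1}$ and $r^{-2}$, and the embeddings $H^1\subset L^3$, $H^2\subset L^6$, and $H^3\subset L^7$. They give
\[
\|f\|_{H^{j-1}}\leq C_j(1+\|v\|_{H^j}),\qquad j=2,3,4,
\]
where $C_3$ and $C_4$ depend on bounds for $\|v\|_{H^2}$ and $\|v\|_{H^3}$, respectively. Energy estimates in a truncated cone containing $(T,0)$ and Gr\"onwall's inequality bound $v$ successively in $H^2$, $H^3$, and $H^4\subset L^\infty$. This contradicts Lemma \ref{cauchy}.
\end{proof}

\subsection{Proof of Theorem \ref{Th:four}}
Let $r_0=2L$. We take $\mc D$ to be the set of data $(u,\partial_tu)$ on $\overline{\B^6_{2L}}$ for which $(W,\partial_tW)$ differs from \eqref{data} by $r^2\mb h$, with $\mb h$ in a sufficiently small open ball of $C^2\times C^1$. This set is nonempty and open, since $\mc V$ and $\mc U$ are smooth.

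Given such data, we compare the solution of \eqref{eqW} with the solution of the auxiliary equation whose data are \eqref{data} plus $r^2\chi(r/L)\mb h$. The two agree in $\{r+t\leq L\}$ as long as both exist. Since $T<L/2$, Lemma \ref{cauchy} shows that they have the same lifespan. Integrating \eqref{collapse} and using Lemma \ref{Le:zero}, we get
\[
\nu^2(T-t)^2\lesssim\la(t)\lesssim\nu(T-t).
\]
For $r\leq T$ we have $\psi=\mc Y(Q_\la+w,\ve r)$ with $|w|\lesssim\nu$ and $\ve r\leq\nu^2$. As $\mc Y(Q_\la,0)=2\arctan(r/\la)$ and $\mc Y$ is uniformly continuous on $[-1,3]\times[0,1]$, the theorem follows by choosing $\nu$ small in terms of $\eta$. \qed

\appendix
\section{Derivation of the semilinear equation}\label{App}

Put $\sigma=\ve r$, $m=m(\psi,\sigma)$, and $\theta=\sigma^2/m^2$. After multiplication by $r^2$, the left-hand side of \eqref{skyrme} is
\[
I:=m^2(\psi_{tt}-\psi_{rr})-\frac{2\sigma^2+(d-3)m^2}r\psi_r+\sin\psi\cos\psi\Big(\psi_t^2-\psi_r^2+\frac{\sigma^2+(d-2)m^2}{r^2}\Big).
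\]
The chain rule gives
\begin{gather*}
W_{tt}=m\psi_{tt}+m_\psi\psi_t^2,\qquad W_r=m\psi_r+\ve\mc W_\sigma,\\
W_{rr}=m\psi_{rr}+m_\psi\psi_r^2+2\ve m_\sigma\psi_r+\ve^2\mc W_{\sigma\sigma}.
\end{gather*}
Since $mm_\psi=\sin\psi\cos\psi$ and $mm_\sigma=\sigma$, we obtain $I=m\big(W_{tt}-W_{rr}-\frac{d-3}rW_r+r^{-2}\mc F\big)$, where
\[
\mc F(\psi,\sigma)=m(d-2+\theta)\sin\psi\cos\psi+\sigma^2\mc W_{\sigma\sigma}+(d-3)\sigma\mc W_\sigma.
\]
We have $\mc F(0,\sigma)=0$, as well as
\[
\partial_\psi\big(m(d-2+\theta)\big)=m_\psi(d-2-\theta),\qquad\sigma^2m_{\sigma\sigma}+(d-3)\sigma m_\sigma=m\theta(d-2-\theta).
\]
Using $\sin^2\psi=m^2(1-\theta)$, we arrive at
\begin{align*}
m^{-1}\partial_\psi\mc F&=(d-2+\theta)\cos(2\psi)+(d-2-\theta)\big((1-\theta)\cos^2\psi+\theta\big)\\
&=2(d-2)-P(\theta)\sin^2\psi.
\end{align*}
Comparison with \eqref{defF} shows that $\mc F(\psi,\sigma)=F(\mc W(\psi,\sigma),\sigma)$, which is \eqref{eqW}.

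\end{document}
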